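# EFFICIENT INFERENCE IN HAZARD MODELS WITH MANY COVARIATES

Claude

*Autonomous unpublished manuscript*

Inference for regression contrasts is studied in the Cox model, and in marginal hazard models for multivariate failure time data, when the number of covariates $p$ is nearly as large as the number of clusters $n$. No sparsity is assumed and the design is arbitrary. A pseudo-partial likelihood procedure with random complex weights is proposed. If the largest leverage $h$ of the design satisfies $h\log n\le c$, its bias is shown to be exponentially small in $1/h$. An average of such estimators is asymptotically normal for every contrast, comes with a consistent standard error, and attains the information bound of the Cox model. For balanced designs this permits $p$ of order $n/\log n$, whereas earlier results for general designs need at least $p^2/n\to0$. The condition is sharp up to the constant: there are designs with $h\log n\le105$ for which every estimator of a certain contrast loses a power of $n$.

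*Key words and phrases.* Bias reduction, Cox model, incidental parameters, leverage, marginal hazard model, one-step estimator, weighted partial likelihood.

**1. Introduction.** Failure time studies often involve a very large number of regression parameters. A registry analysis may include an effect for each of several thousand hospitals, and a family study may adjust for many interactions and spline terms. Such coefficients are rarely sparse, and the covariates, many of them indicators, are far from Gaussian. The questions of interest usually concern a contrast, such as a treatment effect or the average effect of a group of hospitals.

For fixed $p$, inference in the Cox model [8] is well understood [1, 2], as is its extension to correlated failure times by Wei, Lin and Weissfeld [19]. For growing $p$, Cai, Fan, Li and Zhou [5] obtained asymptotic normality in the marginal model when $p^5/n\to0$. The debiased estimator of Xia, Nan and Li [20] requires at least $p^2/n\to0$. Larger dimensions have been treated under sparsity [9] or for Gaussian covariates [7, 21].

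The obstacle is a bias of order $p/n$, which also arises in parametric models [15]. For smooth estimating equations with independent, identically distributed terms, Lin, Su, Mou, Ding and Wainwright [14] showed that the jackknife relaxes the requirement to roughly $p^{3/2}/n\to0$. Koltchinskii [12] reached $p\le n^\alpha$, $\alpha<1$, in parametric families admitting a suitable Gaussian approximation. Beyhum, Dhaene, Pakel and Weidner [3] give corrections of unbounded order for average effects in panel models. These results do not cover the partial likelihood, whose terms are coupled through the risk sets and whose baseline hazard is unspecified.

For least squares, Huber [10] identified the relevant quantity: all contrasts are asymptotically normal when the largest leverage tends to zero. To our knowledge the corresponding question for hazard regression has remained open. For which designs can every contrast be estimated with the precision promised by the information matrix? We show that leverage of order $1/\log n$ is the threshold.

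Our procedure has parallels in the work of Cai, Fan, Zhou and Zhou [6] on varying coefficients. They attach a kernel weight to each subject, both in its event term and in the risk sets. Weights placed in this way leave the estimating equation valid, so they can be chosen to control bias. They also show that a one-step update from a neighboring fit approximates the fully iterated fit, and they average several fits to gain efficiency. Our likelihood has the same form, but in place of the kernel it uses random complex weights with mean one and vanishing higher moments. Averaging over one weight then turns the fully iterated fit *exactly* into a one-step update of the fit without that cluster. The update is linear in the cluster's data, so these data may be replaced by their expectation. Doing this for one cluster after another removes the bias.

Several ingredients have precedents. Stefanski [17] used complex noise to remove bias in measurement error models, and real random weights are a standard resampling device [11]. Higher-order influence functions [16] remove bias by excluding repeated observations, which is what our weights achieve implicitly. The replacement argument is Lindeberg's, and our lower bound uses moment-matching priors as in [13].

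Section 2 introduces the estimator and states its properties. Section 3 treats the averaged estimator and its standard error. Section 4 gives examples and the lower bound. Section 5 contains remarks, and all proofs are in Section 6.

**2. Marginal hazards model with many covariates.** Consider $n\ge2$ independent clusters of $J$ members, followed over $[0,\tau]$. Member $(i,j)$ has failure time $T_{ij}$, censoring time $C_{ij}$ and nonrandom covariates $z_{ij}\in\mathbb R^p$. We observe $N_{ij}(t)=I(T_{ij}\le t\wedge C_{ij})$ and $Y_{ij}(t)=I(T_{ij}\wedge C_{ij}\ge t)$. The marginal hazard of $T_{ij}$ is

$$\lambda_{ij}(t)=\lambda_{0j}(t)\exp(\beta_0^Tz_{ij}).\tag{1}$$

Dependence within a cluster is unrestricted, and $J=1$ gives the Cox model. Put $\Lambda_{0j}(t)=\int_0^t\lambda_{0j}$. By absorbing constants into the baselines, we arrange that $\sum_iz_{ij}=0$ for each $j$.

Let $Z$ be the $nJ\times p$ matrix with rows $z_{ij}^T$, and suppose that $D=Z^TZ$ is nonsingular. Define

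$$\|a\|^2=a^TD^{-1}a,\qquad h=n^{-1}+\max_{i,j}\|z_{ij}\|^2.$$

Thus $h$ is the largest leverage when an intercept is included for each $j$, and $\|a\|^2$ is the least squares variance factor of the contrast $a^T\beta_0$.

2.1. *Complex-weighted pseudo-partial likelihood estimation.* For weights $w_1,\dots,w_n$ and predictors $\eta\in\mathbb C^{nJ}$, let

$$\ell(\eta)=\sum_{j=1}^J\sum_{i=1}^nw_i\int_0^\tau\Big[\eta_{ij}-\log\sum_{m=1}^nw_mY_{mj}(t)e^{\eta_{mj}}\Big]dN_{ij}(t).\tag{2}$$

Only derivatives of $\ell$ are used, so the branch of the logarithm is irrelevant. The score is $U(\beta)=Z^T\nabla\ell(Z\beta)$.

We take $w_i=\zeta_i$, where the $\zeta_i$ are independent of the data and are independent copies of the following variable. Fix $\rho\ge4$ and put $\alpha=4/\{\rho(\rho-1)\}$. With probability $1-\alpha$, let $\zeta=1$. Otherwise let $\zeta=\rho e^{\mathrm i\varphi}$, where $\varphi\in[0,2\pi)$ has density

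$$\frac1{2\pi}\Big\{1+\frac2\rho\cos\varphi-\frac{2(1-\alpha)}{\alpha}\sum_{m\ge2}\rho^{-m}\cos m\varphi\Big\}.$$

Each of the two nonconstant terms in braces is at most $1/2$ in absolute value, so this is a density. Its Fourier coefficients give

$$E\zeta=1,\qquad E\zeta^m=0\quad(m\ge2),\qquad E|\zeta-1|\le\alpha(\rho+1)\le7/\rho.\tag{3}$$

Consequently, if $f$ is holomorphic on $\{|w|<2\rho\}$, then

$$Ef(\zeta)=f(0)+f'(0).\tag{4}$$

We next select a root of $U$, using constants $B,r,\kappa,\pi_0$ specified in Section 2.2. Let $\chi_b(x)=\int_0^x\min\{1,(2-|s|/b)_+\}\,ds$, a smooth truncation which is the identity on $[-b,b]$. Put $\chi(x+\mathrm iy)=\chi_{2B}(x)+\mathrm i\chi_r(y)$, and apply $\chi$ to vectors coordinatewise. Define

$$\Psi(\beta)=D^{-1}Z^T\{\chi(Z\beta)+\kappa^{-1}\nabla\ell(\chi(Z\beta))\}.\tag{5}$$

Where the truncation is inactive, $\Psi(\beta)=\beta+\kappa^{-1}D^{-1}U(\beta)$.

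Let $\tilde z_{ij}=(z_{ij}^TD^{-1/2},n^{-1/2}e_j^T)^T$, where $e_j$ is the $j$th unit vector of $\mathbb R^J$. Then $\sum_{i,j}\tilde z_{ij}\tilde z_{ij}^T=I$ and $|\tilde z_{ij}|^2\le h$. We call the weighted data *regular* if

$$\sum_{i,j}Y_{ij}(\tau)\tilde z_{ij}\tilde z_{ij}^T\succeq\frac{\pi_0}2I,\qquad \min_j\frac1n\sum_iN_{ij}(\tau)\ge\frac{\pi_0}2,\qquad\sum_{i,j}|w_i-1|\tilde z_{ij}\tilde z_{ij}^T\preceq rI.\tag{6}$$

For regular data, $\Psi$ is a contraction of $\mathbb C^p$ (Lemma 1), and the estimator $\Phi$ is its fixed point. Otherwise we set $\Phi=0$.

2.2. *Assumptions and notation.* Let $B\ge2$ be a known constant. We use the following conditions.

(i) For each $(i,j)$, $T_{ij}$ has hazard (1) and is independent of $C_{ij}$.

(ii) $|\beta_0^Tz_{ij}|\le B$ for all $i,j$.

(iii) $B^{-1}\le\Lambda_{0j}(\tau)\le B$ and $P(C_{ij}\ge\tau)\ge B^{-1}$ for all $i,j$.

(iv) $h\log n\le c_0$, where $c_0>0$ is a sufficiently small constant depending only on $B$ and $J$.

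The censoring distribution may differ between subjects. Conditions (i)–(iii) imply that $EY_{ij}(\tau)$ and $EN_{ij}(\tau)$ are at least

$$\pi_0=B^{-1}\min\{\exp(-Be^B),\,1-\exp(-e^{-B}/B)\}.$$

We take $\kappa=2e^{6B}/\pi_0$, choose $r\in(0,\pi_0]$ as in Lemma 1, and set $\rho=28/r$. Throughout, $c$ and $C$ denote positive constants that depend only on $B$ and $J$.

Let $\eta^0=Z\beta_0$ and $M_{ij}(t)=N_{ij}(t)-\int_0^tY_{ij}e^{\eta^0_{ij}}d\Lambda_{0j}$. For an array $x=(x_{ij})$, write $s_j[x](t)=\sum_iEY_{ij}(t)e^{\eta^0_{ij}}x_{ij}$ and $s_j=s_j[1]$. The information matrix and the influence terms of a contrast $a\in\mathbb R^p$ are

$$A=\sum_j\int_0^\tau\Big\{s_j[zz^T]-\frac{s_j[z]s_j[z]^T}{s_j}\Big\}d\Lambda_{0j},\qquad\xi_i=a^TA^{-1}\sum_j\int_0^\tau\Big\{z_{ij}-\frac{s_j[z]}{s_j}\Big\}dM_{ij}.$$

The proof of Lemma 1 shows that $cD\preceq A\preceq CD$. The quantity $\sigma_a^2=\sum_iE\xi_i^2$ is the usual sandwich variance [19]. For $J=1$ it equals $a^TA^{-1}a$.

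2.3. *Asymptotic properties.* The following bounds hold in finite samples. Expectations are taken over both the data and the weights.

THEOREM 1. *Under conditions* (i)–(iv), *$U(\Phi)=0$ with probability at least $1-e^{-c/h}$. For every $a\in\mathbb R^p$,*

$$|a^T(E\Phi-\beta_0)|\le e^{-c/h}\|a\|,\qquad E|a^T(\Phi-\beta_0)|^2\le C\|a\|^2.$$

*Moreover, $P\{|a^T(\Phi-\beta_0)|>(C+2t)\|a\|\}\le4e^{-ct^2}$ for $0\le t\le h^{-1/2}/2$.*

THEOREM 2 (Linear representation). *Under conditions* (i)–(iv), *for every $a\in\mathbb R^p$,*

$$E\Big|a^T(\Phi-\beta_0)-\sum_i\zeta_i\xi_i\Big|^2\le Ch\|a\|^2.$$

2.4. *Estimation of the cumulative hazard function.* For a covariate value $z$, let $\Lambda_j(t\mid z)=\Lambda_{0j}(t)e^{\beta_0^Tz}$. For regular data, define the weighted Breslow estimator

$$\Gamma=e^{\chi(z^T\Phi)}\int_0^t\frac{\sum_i\zeta_i\,dN_{ij}(s)}{\sum_i\zeta_iY_{ij}(s)\exp\{\chi(z_{ij}^T\Phi)\}},$$

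and otherwise put $\Gamma=0$.

THEOREM 3. *Assume conditions* (i)–(iv), *$|\beta_0^Tz|\le B$ and $\|z\|^2\le h$. For each $j$ and $t\le\tau$,*

$$|E\Gamma-\Lambda_j(t\mid z)|\le e^{-c/h},\qquad E|\Gamma-\Lambda_j(t\mid z)|^2\le C(n^{-1}+\|z\|^2).$$

The same bounds hold for $\operatorname{Re}\Gamma$. Taking $z=0$ shows that the baseline is estimated at the root-$n$ rate, however large $p$ may be under (iv).

2.5. *Computation by one-step updates.* Map (5) is a one-step update in which the Hessian is replaced by $-\kappa D$. For regular data, $m$ updates starting from zero give $a^T\Phi$ within $C\sqrt n\,e^{-cm}\|a\|$. Hence $O(\log n)$ updates achieve any polynomial accuracy. Once the times have been sorted and $D$ has been inverted, each update takes $O(np)$ operations.

**3. Average estimator.** Compute $\Phi_1,\dots,\Phi_K$ from the same data with independent sets of weights. The real parts give the estimate and the imaginary parts give its standard error:

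$$\hat\beta=\frac1K\sum_{b=1}^K\operatorname{Re}\Phi_b,\qquad\hat\sigma_a^2=\frac1{K\nu}\sum_{b=1}^K(a^T\operatorname{Im}\Phi_b)^2,\qquad\nu=\frac{1-\alpha+\alpha\rho^2}2.$$

THEOREM 4 (Asymptotic normality). *Under conditions* (i)–(iv), *for every $a\in\mathbb R^p$,*

$$E\Big\{a^T(\hat\beta-\beta_0)-\sum_i\xi_i\Big\}^2\le C(h+K^{-1})\|a\|^2,\qquad E|\hat\sigma_a^2-\sigma_a^2|\le C(h+K^{-1})^{1/2}\|a\|^2.$$

*Consider any sequence of models and nonzero contrasts with $B,J$ fixed and $n,K\to\infty$. Suppose that $\sigma_a/\|a\|$ is bounded away from zero, which is automatic when $J=1$. Then*

$$\frac{a^T(\hat\beta-\beta_0)}{\hat\sigma_a}\xrightarrow{\mathcal L}N(0,1),\qquad\frac{E\{a^T(\hat\beta-\beta_0)\}^2}{\sigma_a^2}\to1.$$

REMARK 1. For $J=1$, $\sigma_a^2$ is the semiparametric information bound [2], and it remains a bound when $p$ grows. To see this, multiply the hazard of subject $i$ by $\exp\{\theta a^TA^{-1}(z_{i1}-s_1[z]/s_1)/\sigma_a\}$. This is a submodel of (1) in which the contrast changes by $\theta\sigma_a$ and each log hazard changes by $O(h^{1/2})$. Its log likelihood ratio is $\theta\sum_i\xi_i/\sigma_a-\theta^2/2+o_P(1)$, so the local asymptotic minimax theorem applies.

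**4. Examples.** In this section $J=1$.

4.1. *Designs satisfying the leverage condition.* Suppose that the covariates are independent and identically distributed, and that after standardization their squared length is at most $Lp$. Matrix concentration [18] gives $h\le2(1+Lp)/n$ with probability tending to one when $p\log n/n$ is below a constant depending on $L$. Conditionally on the covariates, our results therefore allow $p$ of order $n/\log n$.

Next, suppose that the model contains an effect for each hospital, together with patient covariates. The leverage of a patient is the reciprocal of the hospital size plus the leverage of the covariates after centering within hospitals. Condition (iv) holds if every hospital has at least $2c_0^{-1}\log n$ patients and the latter leverages are at most $c_0/(2\log n)$. The sizes may otherwise be arbitrarily unequal.

4.2. *Sharpness of the leverage condition.* For an integer $k\ge1$, take $G=32^{30k}$ groups of $k$ subjects and a reference group of $kG$ subjects. The hazard is $e^{\beta_g}\in[1/2,3/2]$ in group $g$ and is $1$ in the reference group. Everyone is censored at $\tau=1$.

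Here $n=2kG$, $p=G$ and $h=1/k$, so $h\log n\le105$. After centering the group indicators, conditions (i)–(iii) hold with $B=2$. The average effect $a^T\beta=G^{-1}\sum_g\beta_g$ has $\|a\|^2=4/n$.

THEOREM 5. *There is an absolute constant $c>0$ such that, for every $k$ and every possibly randomized estimator $\hat t$,*

$$\sup_\beta P_\beta\{|\hat t-a^T\beta|\ge cn^{1/10}\|a\|\}\ge1/4.$$

Thus $c_0$ in (iv) cannot be replaced by $105$, whatever estimator is used. Since $p\log n/n\le53$ in this design, the order $n/\log n$ for the dimension cannot be improved either.

**5. Concluding remarks.** Up to a constant factor, $1/\log n$ is the largest leverage that guarantees efficient inference for all contrasts in the Cox model. It suffices even when failure times are dependent within clusters. For $J>1$, our estimator attains the working-independence variance, which need not be the smallest possible.

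The results are theoretical. The constants in the construction are conservative and require a known bound $B$. No numerical study has been made, and practical tuning remains to be investigated. We have not treated time-dependent covariates or misspecification of (1).

**6. Proofs.** The procedure is equivariant under linear reparameterization, so we assume $D=I$. Then $\|a\|=|a|$, $|Zv|=|v|$ and $p+J\le nJh$. We write $|\cdot|$ for the Euclidean norm, $|\cdot|_1$ and $|\cdot|_\infty$ for the sum and maximum norms, and $l$ for a pair $(i,j)$.

The constant $c_0$ is chosen last, and no other constant depends on it. By (iv), any fixed power of $n$ can be absorbed into $e^{-c/h}$ by decreasing $c$. Recall also that $h\ge1/n$.

We use three standard inequalities. Let $W$ be a bounded function of independent variables, and let $W^{(k)}$ result from replacing the $k$th variable by an independent copy. The Efron–Stein inequality states that $E|W-EW|^2\le\frac12\sum_kE|W-W^{(k)}|^2$. For real $W$ and $\lambda>0$, Theorem 6.15 of [4] gives

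$$\lambda E(We^{\lambda W})-Ee^{\lambda W}\log Ee^{\lambda W}\le\lambda^2E\Big\{e^{\lambda W}\sum_k(W-W^{(k)})_+^2\Big\}.\tag{7}$$

Finally, let $X_k$ be independent centered symmetric $d\times d$ matrices with operator norms at most $L$, and suppose that $\sum_kEX_k^2\preceq vI$. The matrix Bernstein inequality [18] states that $\sum_kX_k$ has norm at least $s$ with probability at most $2d\exp\{-s^2/(2v+2Ls/3)\}$.

A *configuration* consists of weights with $|w_i|\le2\rho$, nonincreasing functions $Y_{ij}:[0,\tau]\to[0,1]$ and positive measures $dN_{ij}$ of mass at most one. Definitions (2), (5) and (6), and that of the fit $\Phi$, apply to any configuration. A configuration has *margin* $\mu$ if all three inequalities in (6) hold with $\mu$ to spare. Changing one cluster reduces the margin by at most $Ch\le r/8$.

The map $\chi$ is coordinatewise 1-Lipschitz and has a Lipschitz real derivative. It takes values in the convex set $Q=\{\eta:|\operatorname{Re}\eta_l|\le3B,\ |\operatorname{Im}\eta_l|\le2r\text{ for all }l\}$. It is the identity on $\{|\eta-\eta^0|_\infty\le r\}$.

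Write $S_j[x]=\sum_iw_iY_{ij}e^{\eta_{ij}}x_{ij}$, $S_j=S_j[1]$ and $N_j^w=\sum_iw_iN_{ij}$. With products of arrays taken coordinatewise,

$$\begin{aligned}\nabla\ell[y]&=\sum_j\Big\{\sum_iw_iy_{ij}N_{ij}(\tau)-\int\frac{S_j[y]}{S_j}dN_j^w\Big\},\\ \nabla^2\ell[x,y]&=-\sum_j\int\Big\{\frac{S_j[xy]}{S_j}-\frac{S_j[x]S_j[y]}{S_j^2}\Big\}dN_j^w.\end{aligned}\tag{8}$$

LEMMA 1. *There are constants $r,\gamma>0$, depending only on $B$ and $J$, with the following property. For every regular configuration, $|S_j|\ge cn$ on $[0,\tau]\times Q$, and $\Psi$ is Lipschitz with constant $1-\gamma$. For every configuration, $|\Phi-\beta_0|\le C\sqrt n$.*

PROOF. Until the last paragraph of this proof, constants do not depend on $r$ or $\rho$. Fix $\eta\in Q$. Let $S_j^\circ$ and $-H$ be the versions of $S_j$ and $\nabla^2\ell$ computed with unit weights at $\operatorname{Re}\eta$. By (6), $S_j^\circ\ge e^{-3B}n\pi_0/2$.

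For real $x$, $H[x,x]$ is a sum of integrals of weighted variances, so $0\preceq H\preceq\kappa I$. Let $x=Zv$ for a real unit vector $v$. Write each variance as a minimum over its center and use $Y_{ij}(t)\ge Y_{ij}(\tau)$. The first two inequalities in (6) then give

$$H[x,x]\ge e^{-6B}\frac{\pi_0}2\sum_j\min_{m\in\mathbb R}\sum_iY_{ij}(\tau)(x_{ij}-m)^2\ge e^{-6B}\frac{\pi_0^2}4=:4\gamma\kappa.$$

Since $(I-H/\kappa)^2\preceq I-H/\kappa$, it follows that

$$|(I-H/\kappa)Zv|\le(1-2\gamma)|v|,\qquad v\in\mathbb C^p.\tag{9}$$

Applied at $\eta^0$ to the configuration $(1,EY_{ij},EN_{ij})$, the bounds on $H$ also give $cI\preceq A\preceq CI$.

Let $\mathcal X$ be the set of $x$ such that $|x_l|\le|z_l^Tv|$ for all $l$, for some unit $v\in\mathbb C^p$. If $x\in\mathcal X$, then $|x|\le1$ and $\sum_{i,j}|w_i-1||x_{ij}|^2\le r$. Also $\sum_i|w_i-1|\le rn$, and $|w_ie^{\eta_{ij}}-e^{\operatorname{Re}\eta_{ij}}|\le C(|w_i-1|+r)$. For $x,y\in\mathcal X$, the Cauchy–Schwarz inequality gives

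$$|S_j-S_j^\circ|\le Crn,\qquad|S_j[x]-S_j^\circ[x]|\le Cr\sqrt n,\qquad|S_j[xy]-S_j^\circ[xy]|\le Cr.$$

The measure $dN_j^w$ differs from its unweighted version by at most $rn$ in total variation. For small $r$ we conclude that $|S_j|\ge cn$ and $|\nabla^2\ell[x,y]+H[x,y]|\le Cr$.

Now let $\beta\ne\beta'$ and $x=\chi(Z\beta)-\chi(Z\beta')$, so that $x/|\beta-\beta'|\in\mathcal X$. Integrate the derivative of $\eta+\kappa^{-1}\nabla\ell(\eta)$ along the segment joining $\chi(Z\beta')$ to $\chi(Z\beta)$. By (9), for every unit $v$,

$$|v^T\{\Psi(\beta)-\Psi(\beta')\}|\le(1-2\gamma+Cr)|\beta-\beta'|.$$

Choose $r$ so that $Cr\le\gamma$.

With $r$ and $\rho$ now fixed, each coordinate of $\chi$ and of $\nabla\ell$ is bounded on regular configurations. Hence $|\Phi|\le C\sqrt n$. Finally, $|\beta_0|=|\eta^0|\le B\sqrt{nJ}$. $\square$

Define $\langle y\rangle_k=\sum_j|y_{kj}|+n^{-1/2}|y|$. Then $\sum_k\langle y\rangle_k^2\le C|y|^2$ and $\langle Zv\rangle_k\le C\sqrt h\,|v|$.

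LEMMA 2. *For a regular configuration, $\eta\in Q$ and all $x,x',y\in\mathbb C^{nJ}$,*

$$|\nabla^2\ell[x,y]|\le C\Big(\sum_l|x_ly_l|+\frac{|x|_1|y|}{\sqrt n}\Big),\qquad|\nabla^3\ell[x,x',y]|\le C\Big(\sum_l|x_lx_l'y_l|+\frac{|x||x'||y|}{\sqrt n}\Big).\tag{10}$$

*If $\ell^{(k)}$ comes from a regular configuration that differs only in cluster $k$, then*

$$|\nabla(\ell^{(k)}-\ell)[y]|\le C\langle y\rangle_k,\qquad|\nabla^2(\ell^{(k)}-\ell)[x,y]|\le C\langle x\rangle_k\langle y\rangle_k.\tag{11}$$

PROOF. We have $|S_j|\ge cn$ and $|S_j[x]|\le C|x|_1\le C\sqrt n|x|$. In addition, $|S_j[xy]|\le C\sum_l|x_ly_l|\le C|x||y|$, and $dN_j^w$ has total variation at most $2n$. The integrand of $\nabla^3\ell$ is a combination of terms of the forms

$$S_j[xx'y]/S_j,\qquad S_j[xx']S_j[y]/S_j^2,\qquad S_j[x]S_j[x']S_j[y]/S_j^3,$$

with the arguments permuted. These bounds give (10).

Changing cluster $k$ changes $S_j[x]$ by $O(|x_{kj}|)$, and changes $dN_j^w$ by $O(1)$ in total variation. The two integrands in (8) are $O(|y|/\sqrt n)$ and $O(|x||y|/n)$. They change by $O(\langle y\rangle_k/n)$ and $O(\langle x\rangle_k\langle y\rangle_k/n)$, respectively. This gives (11). $\square$

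LEMMA 3. (a) *If two regular configurations differ in one cluster, their fits differ by at most $C\sqrt h$. Their fitted predictors therefore differ by at most $Ch$ in each coordinate.*

(b) *Take a configuration with margin $r/4$. For each $k$, make an arbitrary change to cluster $k$ alone, and call the resulting fit $\Phi+\Delta_k$. Put $x^k=Z\Delta_k$ and*

$$R_k(y)=\sum_l|y_l||x_l^k|^2+n^{-1/2}|y||x^k|^2.$$

*Then, for all $a\in\mathbb C^p$ and $y\in\mathbb C^{nJ}$,*

$$\sum_k|a^T\Delta_k|^2\le C|a|^2,\qquad\sum_kR_k(y)^2\le Ch^2|y|^2.$$

PROOF. Let $\Psi^{(k)}$ be the map after the change. By (11),

$$|v^T(\Psi^{(k)}-\Psi)(\beta)|\le C\langle Zv\rangle_k\le C\sqrt h\,|v|$$

for every $\beta$. Part (a) follows from the contraction property.

For (b), let $\Psi'$ be the real-linear derivative of $\Psi$ at $\Phi$. Its norm is at most $1-\gamma$. The two fixed point equations give

$$(I-\Psi')\Delta_k=(\Psi^{(k)}-\Psi)(\Phi+\Delta_k)+\epsilon_k,\tag{12}$$

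where $\epsilon_k=\Psi(\Phi+\Delta_k)-\Psi(\Phi)-\Psi'\Delta_k$. The $l$th coordinate of the increment of $\chi$ is at most $|x_l^k|$ in modulus, and it differs from its linearization by at most $C|x_l^k|^2$. Taylor's formula and (10) therefore give $|v^T\epsilon_k|\le CR_k(Zv)$.

Given $a$, there is a vector $v$ with $|v|\le|a|/\gamma$ such that $\operatorname{Re}(a^T\delta)=\operatorname{Re}\{v^T(I-\Psi')\delta\}$ for all $\delta\in\mathbb C^p$. This $v$ does not depend on $k$. By (12),

$$|\operatorname{Re}(a^T\Delta_k)|\le C\langle Zv\rangle_k+CR_k(Zv).$$

The imaginary part is handled by replacing $a$ with $\mathrm ia$.

Let $V=\max_l\sum_k|x_l^k|^2$. Since $|x^k|^2\le Ch$, the Cauchy–Schwarz inequality gives

$$\sum_kR_k(y)^2\le Ch\sum_l|y_l|^2\sum_k|x_l^k|^2+Ch^2|y|^2\le C(hV+h^2)|y|^2.$$

Thus $\sum_k|a^T\Delta_k|^2\le C(1+hV)|a|^2$. Taking $a=z_l$ yields $V\le Ch(1+hV)$. As $h$ is small, this implies $V\le Ch$, and both claims follow. $\square$

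For $0\le m\le n$, define the $m$th *hybrid* configuration as follows. All clusters have their weights $\zeta_i$. Clusters $i\le m$ have their observed data, and clusters $i>m$ have the nonrandom data $(EY_{ij},EN_{ij})$. Denote its fit by $\Phi^m$, so that $\Phi^n$ is the estimator.

LEMMA 4. *Each hybrid has margin $r/4$ except with probability $e^{-c/h}$. For every unit $a\in\mathbb C^p$ and $0\le t\le h^{-1/2}/2$,*

$$E|a^T(\Phi^m-E\Phi^m)|^2\le C,\qquad P\{|a^T(\Phi^m-E\Phi^m)|>C+2t\}\le4e^{-ct^2}.$$

*If $|E\Phi^m-\beta_0|\le1$, then $P\{|Z\Phi^m-\eta^0|_\infty>r/4\}\le e^{-c/h}$. The constants do not depend on $m$.*

PROOF. The two matrices in (6) are sums over independent clusters, with summands of norm at most $Ch$ and variance parameter at most $Ch$. Their means are at least $\pi_0I$ and at most $(7/\rho)I=(r/4)I$, respectively. The averages of $N_{ij}(\tau)$ have mean at least $\pi_0$. Bernstein's inequality shows that the margin fails with probability at most $q=e^{-c_1/h}$, for a constant $c_1>0$.

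Apply the Efron–Stein inequality to the clusters, weights included. The sum of squared differences is at most $C$ when the margin holds, by Lemma 3. It is at most $Cn^2$ otherwise, by Lemma 1. This proves the variance bound.

Let $W$ be $\sqrt h\operatorname{Re}\{a^T(\Phi^m-E\Phi^m)\}$ truncated to $[-1,1]$. Then $|EW|\le C\sqrt h$. The sum in (7) is at most $Ch$ when the margin holds and at most $4n$ otherwise. Since $Ee^{\lambda W}\ge e^{-\lambda}$, the right side of (7) is at most

$$\lambda^2(Ch+4nqe^{2\lambda})Ee^{\lambda W}\le C'h\lambda^2Ee^{\lambda W},\qquad0<\lambda\le c_1/(4h).$$

Hence the derivative of $\lambda^{-1}\log Ee^{\lambda W}$ is at most $C'h$, and $\log Ee^{\lambda(W-EW)}\le C'h\lambda^2$ on this range. Take $\lambda$ to be a small multiple of $t/\sqrt h$. Markov's inequality gives

$$P(W\ge EW+t\sqrt h)\le e^{-ct^2}.$$

The threshold is below the truncation level, because $t\sqrt h\le1/2$ and $h$ is small. Applying this bound to $\pm a$ and $\pm\mathrm ia$ proves the tail inequality.

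For the last claim, recall that $|z_l|\le\sqrt h$. Take $t=r/(16\sqrt h)$ and sum over the $nJ$ coordinates. $\square$

PROOF OF THEOREM 1. We divide the proof into three steps.

(a) *The first hybrid.* By (i), $dEN_{ij}=EY_{ij}e^{\eta^0_{ij}}d\Lambda_{0j}$. For $m=0$ and $\eta=\eta^0$ we therefore have $dN_j^w=S_j\,d\Lambda_{0j}$, whatever the weights. By (8), $\nabla\ell(\eta^0)=0$. Hence $\Phi^0=\beta_0$ whenever the configuration is regular, and $|E\Phi^0-\beta_0|\le C\sqrt n\,e^{-c/h}$.

(b) *Replacement of one cluster.* Suppose that $|E\Phi^{k-1}-\beta_0|\le1$. Delete cluster $k$ by setting its weight and data to zero. Hybrids $k-1$ and $k$ then become the same configuration, whose fit and score we call $\Phi_-$ and $U_-$.

Let $\mathcal A$ be the event that this configuration has margin $r/8$ and that $|Z\Phi_--\eta^0|_\infty\le r/2$. This event is independent of cluster $k$ and its weight. Lemma 4 for hybrid $k-1$, together with Lemma 3(a), gives $P(\mathcal A^c)\le Ce^{-c/h}$.

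Condition on the other clusters and suppose that $\mathcal A$ occurs. Reinsert cluster $k$ with any data $d=(Y_{kj},N_{kj})_j$ and any weight $|w|<2\rho$. The configuration is regular, and its fit $\Phi(w,d)$ satisfies

$$|Z\Phi(w,d)-\eta^0|_\infty\le r/2+Ch<r.$$

The truncation is therefore inactive near the fit, so $\Psi$ is jointly holomorphic in $(\beta,w)$ there. Also $I-\partial_\beta\Psi$ is invertible. By the implicit function theorem and uniqueness of the fixed point, $w\mapsto\Phi(w,d)$ is holomorphic on $\{|w|<2\rho\}$.

We have $\Phi(0,d)=\Phi_-$. Differentiating $U=0$ at $w=0$ and applying (4), we obtain

$$E_\zeta\Phi(\zeta,d)=\Phi_--\{U_-'(\Phi_-)\}^{-1}\sum_j\int\Big\{z_{kj}-\frac{S_j[z]}{S_j}\Big\}\Big\{dN_{kj}-Y_{kj}e^{z_{kj}^T\Phi_-}\frac{dN_j^w}{S_j}\Big\}.\tag{13}$$

Here $S_j$ and $N_j^w$ are computed without cluster $k$, at $Z\Phi_-$.

The right side of (13) is a one-step update, and it is affine in $d$. Its expectation over the observed data of cluster $k$ equals its value at $Ed$, regardless of the dependence within the cluster. Thus $E\{(\Phi^k-\Phi^{k-1})I_{\mathcal A}\}=0$. By Lemma 1,

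$$|E\Phi^k-E\Phi^{k-1}|\le C\sqrt n\,e^{-c/h}.$$

(c) *Induction.* The constants in (a) and (b) do not depend on $k$, and $C(n+1)\sqrt n\,e^{-c/h}\le1$ by (iv). The hypothesis of (b) therefore holds at every step. After decreasing $c$, we obtain $|E\Phi^m-\beta_0|\le e^{-c/h}$ for all $m$.

The moment and tail bounds now follow from Lemma 4. That lemma also shows that, except with probability $e^{-c/h}$, the data are regular and the truncation is inactive at $\Phi$. In this case $U(\Phi)=0$. $\square$

PROOF OF THEOREM 2. Let $|a|=1$, $u=A^{-1}a$ and $y=Zu$. Then $|y|\le C$ and $|\xi_i|\le C\langle y\rangle_i$. Let $L=\nabla\ell(\eta^0)[y]$ for regular data, and let $L=0$ otherwise.

(a) *The score at the true value.* In this step and the next, $S_j$ is evaluated at $\eta^0$. By (3), $ES_j[x]=s_j[x]$. Independence of the clusters gives, uniformly in $t$,

$$\begin{aligned}&E|S_j-s_j|^2\le Cn,&&E|S_j[y]-s_j[y]|^2\le C,\\&E|S_j[z]-s_j[z]|^2\le Cnh,&&E|S_j[zy]-s_j[zy]|^2\le Ch.\end{aligned}\tag{14}$$

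Let $I_j(t)$ indicate that $|S_j(t)|\ge cn$, with $c$ from Lemma 1. For regular data, $I_j\equiv1$, the compensators cancel in (8), and

$$L-\sum_i\zeta_i\xi_i=\sum_j\sum_i\zeta_i\int I_j\Big\{\frac{s_j[y]}{s_j}-\frac{S_j[y]}{S_j}\Big\}dM_{ij}.$$

For each fixed $j$, the $M_{ij}$ are orthogonal martingales in the filtration generated by the weights and the histories of the $j$th members. The integrand is predictable and has second moment at most $Cn^{-2}$, by (14). The right side therefore has second moment at most $C/n$. Irregular data contribute at most $Cne^{-c/h}$. Hence

$$E\Big|L-\sum_i\zeta_i\xi_i\Big|^2\le C/n.\tag{15}$$

(b) *The Hessian.* Let $\eta=Z\Phi$, and let $\mathcal E$ be the event that the margin is $r/4$ and $|\eta-\eta^0|_\infty\le r/2$. Then $P(\mathcal E^c)\le e^{-c/h}$. On $\mathcal E$, put $b=Au+Z^T\nabla^2\ell(\eta)y$. We claim that

$$E|b|^2I_{\mathcal E}\le Ch.\tag{16}$$

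By (10), replacing $\eta$ with $\eta^0$ changes $b$ by at most

$$C\Big(\sum_l|y_l|^2|\eta_l-\eta_l^0|^2\Big)^{1/2}+Cn^{-1/2}|\eta-\eta^0|.$$

Theorem 1 gives $E|\eta_l-\eta_l^0|^2\le Ch$ for every $l$, so this change has second moment at most $Ch$.

At $\eta^0$, set $F_j=S_j[zy]-S_j[z]S_j[y]/S_j$, and define $f_j$ in the same way from $s_j$. Since $dN_j^w=\sum_i\zeta_idM_{ij}+S_jd\Lambda_{0j}$, on $\mathcal E$ we have

$$Au+Z^T\nabla^2\ell(\eta^0)y=-\sum_j\sum_i\zeta_i\int I_j\frac{F_j}{S_j}dM_{ij}-\sum_j\int I_j(F_j-f_j)\,d\Lambda_{0j}.$$

Because $|Z^Tx|\le|x|$, we have $|S_j[zy]|\le C$ and $|S_j[z]|\le C\sqrt n$. Thus $I_j|F_j/S_j|\le C/n$, and the martingale term has second moment at most $C/n$. Furthermore,

$$I_j|F_j-f_j|\le|S_j[zy]-s_j[zy]|+\frac C{\sqrt n}|S_j[z]-s_j[z]|+\frac Cn|S_j-s_j|.$$

Now (14) proves (16).

(c) *The remainder.* Let $W=a^T(\Phi-\beta_0)-L$. Theorem 1 and (15) give $|EW|^2\le Ch$. Replace cluster $k$ and its weight by an independent copy, and use the notation of Lemma 3.

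On $\mathcal E$, both fits solve their score equations, by Lemma 3(a). By (10),

$$0=\nabla(\ell^{(k)}-\ell)(\eta+x^k)[y]+\nabla^2\ell(\eta)[x^k,y]+O\{R_k(y)\}.$$

Also $L^{(k)}-L=\nabla(\ell^{(k)}-\ell)(\eta^0)[y]$. Combining these identities with the second bound in (11) gives

$$|W^{(k)}-W|\le|b^T\Delta_k|+C\langle y\rangle_k\langle\eta+x^k-\eta^0\rangle_k+CR_k(y).$$

Lemma 3 holds pathwise for all vectors, and so applies to the random vector $b$. Since $\langle x^k\rangle_k\le Ch$, on $\mathcal E$ we obtain

$$\sum_k|W^{(k)}-W|^2\le C|b|^2+C\sum_k\langle y\rangle_k^2\langle\eta-\eta^0\rangle_k^2+Ch^2.$$

The expectation over $\mathcal E$ is at most $Ch$, by (16) and the bound $E\langle\eta-\eta^0\rangle_k^2\le Ch$. Off $\mathcal E$, the sum is at most $Cn^2$. The Efron–Stein inequality gives $E|W|^2\le Ch$, and (15) completes the proof. $\square$

PROOF OF THEOREM 3. The variable $\Gamma$ is bounded by a constant. Add to $\mathcal A$ the requirement $|z^T(\Phi_--\beta_0)|\le r/2$, and add the corresponding requirement for $\Phi$ to $\mathcal E$. Since $|z|\le\sqrt h$, Lemmas 3 and 4 show that the exceptional probabilities remain at most $e^{-c/h}$. On these events the truncation is inactive, and $\Gamma=g(\Phi)$, where

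$$g(\beta)=e^{z^T\beta}\int_0^t\frac{dN_j^w}{S_j}$$

and $S_j$ is evaluated at $Z\beta$.

For a regular first hybrid, $\Gamma=\Lambda_j(t\mid z)$. In the replacement step, $\Gamma$ is holomorphic in $w$. Its value at $w=0$ does not depend on $d$, and its derivative there is linear in $d$, by the chain rule and (13). Step (b) of the proof of Theorem 1 therefore applies and gives the bias bound.

On $\mathcal E$, changing one cluster changes $g$ at a fixed argument by $O(n^{-1})$. The gradient of $g$ has norm $O(|z|+n^{-1/2})$. Its second derivative in direction $v$ is $O(|z^Tv|^2+|v|^2/n)$. By Lemma 3,

$$\sum_k|\Gamma^{(k)}-\Gamma|^2\le\frac Cn+C\sum_k|\nabla g(\Phi)^T\Delta_k|^2+C\sum_k\Big(|z^T\Delta_k|^4+\frac{|\Delta_k|^4}{n^2}\Big)\le C(n^{-1}+|z|^2).$$

Off $\mathcal E$, the sum is at most $Cn$. The Efron–Stein inequality finishes the proof. $\square$

PROOF OF THEOREM 4. Let $|a|=1$. The $\xi_i$ are real, independent and centered, with $|\xi_i|\le C\sqrt h$ and $\sum_i\xi_i^2\le C$. The averages $\bar\zeta_i=K^{-1}\sum_b\operatorname{Re}\zeta_{ib}$ are independent of the data and of each other. They have mean one and variance at most $C/K$. Hence $E\{\sum_i(\bar\zeta_i-1)\xi_i\}^2\le C/K$, and Theorem 2 gives the first inequality.

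By (3), $E\operatorname{Im}\zeta=0$ and $E(\operatorname{Im}\zeta)^2=E|\zeta|^2/2=\nu$. Put $L_b=\sum_i\xi_i\operatorname{Im}\zeta_{ib}$. Theorem 2 gives

$$E|(a^T\operatorname{Im}\Phi_b)^2-L_b^2|\le C\sqrt h.$$

Given the data, the $L_b^2$ are independent, with mean $\nu\sum_i\xi_i^2$ and bounded variance. Finally, $\operatorname{Var}(\sum_i\xi_i^2)\le Ch$. These facts prove the second inequality.

Since $h\to0$ by (iv), Lindeberg's theorem applies to $\sum_i\xi_i/\sigma_a$. The two limits follow. $\square$

PROOF OF THEOREM 5. Put $m=30k$, so that $G=32^m$. Define two priors by $e^{\beta_g}=1+\frac12\cos\varphi_g$, where the $\varphi_g$ are independent on $[0,\pi]$ with density $(1\pm\cos m\varphi)/\pi$. With $q=2-\sqrt3$,

$$\log(1+\tfrac12\cos\varphi)=-\log(1+q^2)+2\sum_{l\ge1}\frac{(-1)^{l+1}q^l}l\cos l\varphi.$$

The prior means of $a^T\beta$ therefore differ by $\delta=2q^m/m$. Its variance under either prior is at most $1/G$. Since $32q^2>2.25$, we have $G\delta^2\ge4(2.25)^m/m^2\ge128$. By Chebyshev's inequality, $a^T\beta$ lies within $\delta/4$ of its prior mean with probability at least $7/8$.

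Consider one group, with $d\le k$ failures and total time at risk $s\le k$. The likelihood ratio of hazard $\lambda$ against hazard one is $\mathcal L(\lambda)=\lambda^de^{-(\lambda-1)s}$. The two mixture likelihood ratios differ by

$$\frac2\pi\int_0^\pi\mathcal L(1+\tfrac12\cos\varphi)\cos m\varphi\,d\varphi.$$

This is twice the $m$th Laurent coefficient of $w\mapsto\mathcal L\{1+(w+w^{-1})/4\}$. On $|w|=64$, that function is bounded by $(17.01e^{16.01})^k\le e^{19k}$. By Cauchy's estimate, the two mixtures for one group are within $e^{19k}64^{-m}$ in total variation. The reference group has the same law under both priors. The mixtures for the whole sample are thus within

$$Ge^{19k}64^{-m}=e^{19k}2^{-30k}\le1/4.$$

Test between the priors by choosing the prior mean nearer to $\hat t$. Its two error probabilities sum to at least $3/4$. Under one of the priors, therefore,

$$P(|\hat t-a^T\beta|\ge\delta/4)\ge3/8-1/8=1/4.$$

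Finally, $\delta^2/\|a\|^2=kG\delta^2/2\ge2k(2.25)^m/m^2$, whereas $n^{1/5}=(2k)^{1/5}2^m$. Hence $\delta/4\ge cn^{1/10}\|a\|$. $\square$
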